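\documentclass[1p]{elsarticle}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\C}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\N}{\mathbb N}
\newcommand{\Qp}{\mathbb Q_+}
\newcommand{\Rp}{\mathbb R_+}
\newcommand{\fwd}{\sqsubseteq_{\mathbf F}}
\newcommand{\bwd}{\sqsubseteq_{\mathbf B}}
\newcommand{\bfs}{\sqsubseteq_{\mathbf{BF}}}
\newcommand{\fbs}{\sqsubseteq_{\mathbf{FB}}}
\newcommand{\chain}{\sqsubseteq_{*}}

\begin{document}
\begin{frontmatter}
\title{The Exact Strength of Quantitative Simulations by Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

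\begin{abstract}
Urabe and Hasuo proved that a forward or backward simulation matrix between
weighted automata implies language inclusion. We strengthen this theorem to
an equivalence. Over the nonnegative integers, rationals or reals, a finite
chain of simulation matrices connects two finite word or tree automata if and
only if the difference of their languages is computed by a finite automaton
with nonnegative weights; two simulations then suffice. We prove that this
condition is undecidable, even for six-state automata with fixed positive
transition matrices whose language inclusion is guaranteed. It follows that
$\N$-rationality of $\mathbb Z$-rational series is undecidable, which settles
a long-standing open problem, and so is realizability by a hidden Markov
model. We also give a class of inclusions for which chains are complete, and
treat the max-plus semiring.
\end{abstract}
\end{frontmatter}

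\section{Introduction}

Many correctness statements about quantitative systems compare two numbers
for each behavior: a failure should be no more probable than a specification
allows, or a profit no smaller than was promised. Such a statement is an
infinite family of inequalities. This paper is about which of these families
have a finite proof by simulation.

\subsection{Language Inclusion and Simulation Matrices}

An automaton $\A$ with weights in an ordered semiring $S$ gives each word $w$
a weight $L(\A)(w)$. \emph{Language inclusion} $L(\A)\sqsubseteq L(\B)$ is the
pointwise order. It is undecidable for probabilistic and for max-plus
automata~\cite{BC,Krob}.

Urabe and Hasuo~\cite{UH} introduced \emph{forward} and \emph{backward
simulation matrices}, solutions of finite systems of inequalities, as
certificates of inclusion. Their core result is \emph{soundness}:
\begin{equation}\label{eq:UH}
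 \A\fwd\B\ \text{ or }\ \A\bwd\B
 \quad\Longrightarrow\quad L(\A)\sqsubseteq L(\B)
\end{equation}
(\cite[Corollary~3.7]{UH} for words, \cite[Theorem~7.13]{UH} for trees).

\subsection{Chains of Simulations}

The converse of~\eqref{eq:UH} fails, and two remedies appear in~\cite{UH}.
One is to pass through an intermediate automaton. This is complete, but only
because that automaton may be infinite. The other is \emph{partial execution},
which unfolds $\A$ and $\B$ before a matrix is sought. When it succeeds, it
yields a finite \emph{chain} of simulation matrices through finite
automata~\cite[Lemma~4.5]{UH}. We write $\A\chain\B$ if some such chain
exists. This relation is the limit of what~\eqref{eq:UH} can prove by finite
means.

\subsection{Contribution: What Chains Prove, and Whether One Exists}

Call a function \emph{$S$-rational} if a finite $S$-weighted automaton
computes it. Write $\A\bfs\B$ if $\A\bwd\C\fwd\B$ for some finite $\C$.

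\begin{theorem}[main theorem]\label{thm:main}
Let $S$ be $\N$, $\Qp$ or $\Rp$, with the usual operations.
\begin{enumerate}
\item For finite word or tree automata,
\[
 \A\chain\B\iff\A\bfs\B\iff L(\B)-L(\A)\text{ is $S$-rational}.
\]
\item This condition is undecidable. It remains so for six-state word
automata that share fixed positive transition matrices and a fixed final
vector, and for which $L(\A)\le L(\B)$ is guaranteed.
\item Over $\Qp$ and $\Rp$, inclusion between word automata implies
$\A\chain\B$ if $\B$ is balanced (Definition~\ref{def:bal}) and
$L(\A)(w)=o(L(\B)(w))$ as $|w|\to\infty$. Under either hypothesis alone,
$\A\chain\B$ is still undecidable.
\end{enumerate}
\end{theorem}

Item~1 replaces the conclusion of~\eqref{eq:UH} by the strongest possible one.
Item~2 is the principal result. It does not follow from undecidability of
inclusion, since all its instances satisfy inclusion. It has the following
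consequences.
\begin{itemize}
\item It is undecidable whether a $\mathbb Z$-rational series is
$\N$-rational. Lopez~\cite[Problem~1]{Lopez} records this as a long-standing
open problem and traces it to Karhum\"aki~\cite{Kar}.
\item It is undecidable whether a stationary process of rank at most six is
generated by a finite hidden Markov model.
\item Existence of a convex polyhedral invariant is undecidable for unguarded
affine programs in five variables. The recent undecidability theorem of
Monniaux~\cite{Mon} uses guards and six variables.
\item It is undecidable whether partial execution ever creates a simulation
matrix.
\end{itemize}

\subsection{Organization of the paper}

Section~\ref{sec:prelim} fixes definitions. Items~1, 2 and~3 are proved in
Sections~\ref{sec:chains}, \ref{sec:undec} and~\ref{sec:margin}, respectively.
Section~\ref{sec:maxplus} concerns max-plus automata. Earlier work is
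discussed in Section~\ref{sec:related}, and Section~\ref{sec:concl} lists what
remains open.

\section{Preliminaries}\label{sec:prelim}

\subsection{Semiring-Weighted Automata}

Semirings are commutative and carry a partial order $\sqsubseteq$ for which
both operations are monotone and $0$ is least. Matrices are compared
entrywise. \emph{All automata and alphabets are finite.}

\begin{definition}[naturally ordered, polyhedral]
A semiring $S$ is \emph{naturally ordered} if $x\sqsubseteq y$ implies $x+d=y$
for some $d\in S$. It is \emph{polyhedral} if, for all finite matrices $U,U'$
over $S$, the semimodule $\{x\in S^n\mid Ux\sqsubseteq U'x\}$ is finitely
generated.
\end{definition}

\begin{example}
The \emph{plus-times} semirings $\N,\Qp,\Rp$, the \emph{max-plus} semiring
$([-\infty,\infty),\max,+)$ and the Boolean semiring are naturally ordered.
So are the completions with $\infty$ used in~\cite{UH}. The five semirings
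just listed are also polyhedral: by Gordan's lemma for $\N$, by the
Minkowski--Weyl theorem for $\Qp$ and $\Rp$~\cite{Sch}, by~\cite{BH} for
max-plus, and by finiteness for the Boolean semiring.
\end{example}

\begin{definition}[weighted automaton]
A \emph{tree automaton} $\A$ over a ranked alphabet $\Sigma$ has a state set
$Q$, an initial row vector $\alpha\in S^Q$, and a matrix
$M(a)\in S^{Q\times Q^n}$ for each $n$-ary letter $a$. For column vectors
$\varphi_i$ we abbreviate $M(a)(\varphi_1\otimes\dots\otimes\varphi_n)$ to
$M(a)[\varphi_1,\dots,\varphi_n]$. The language of $\A$ is given by
\[
 L(\A)(t)=\alpha\,\Phi(t),\qquad
 \Phi(a(t_1,\dots,t_n))=M(a)[\Phi(t_1),\dots,\Phi(t_n)].
\]
A \emph{word automaton} is the special case of unary letters and one nullary
symbol, whose matrix is the final vector $\beta$. Then
$L(\A)(w)=\alpha M(w)\beta$, where $M(a_1\cdots a_k)=M(a_1)\cdots M(a_k)$.
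\end{definition}

Any family of multilinear maps on $S^Q$ comes from such matrices $M(a)$.
Subscripts indicate the automaton to which the data belong.

Functions on $\Sigma^*$ are also called \emph{series}. The \emph{residual}
$w^{-1}f$ of a series $f$ is $v\mapsto f(wv)$. We use the following standard
criterion~\cite[Chapter~1]{BR}.

\begin{lemma}[stable semimodules]\label{lem:stable}
A series is $S$-rational if and only if it lies in a finitely generated
$S$-subsemimodule of $S^{\Sigma^*}$ that is closed under residuals.\qed
\end{lemma}

\subsection{Simulation Matrices}

\begin{definition}[simulation matrix~\cite{UH}]
A matrix $X\in S^{Q_\B\times Q_\A}$ witnesses $\A\fwd\B$ if
\[
 \alpha_\A\sqsubseteq\alpha_\B X,\qquad
 XM_\A(a)\sqsubseteq M_\B(a)X^{\otimes n}\quad\text{for each $n$-ary $a$}.
\]
A matrix $X\in S^{Q_\A\times Q_\B}$ witnesses $\A\bwd\B$ if
\[
 \alpha_\A X\sqsubseteq\alpha_\B,\qquad
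 M_\A(a)X^{\otimes n}\sqsubseteq XM_\B(a)\quad\text{for each $n$-ary $a$}.
\]
The relation $\chain$ is the transitive closure of ${\fwd}\cup{\bwd}$. We
write $\A\bfs\B$ if $\A\bwd\C\fwd\B$ for some $\C$, and $\A\fbs\B$ if
$\A\fwd\C\bwd\B$ for some $\C$.
\end{definition}

Unlike in~\cite{UH}, the automaton $\C$ is required to be finite. For word
automata the nullary conditions read $X\beta_\A\sqsubseteq\beta_\B$ and
$\beta_\A\sqsubseteq X\beta_\B$, respectively. The \emph{transpose} of a word
automaton is obtained by transposing all matrices and exchanging $\alpha$ with
$\beta$. Transposition exchanges $\fwd$ with $\bwd$, and so preserves $\chain$.

\section{Soundness and Completeness of Chains}\label{sec:chains}

A \emph{remainder} for $(\A,\B)$ is an automaton $\D$ with
$L(\A)+L(\D)=L(\B)$. An \emph{invariant} for $(\A,\B)$ is a finitely generated
subsemimodule $K\subseteq S^{Q_\A}\times S^{Q_\B}$ such that:
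\begin{itemize}
\item $K$ is closed under the operations $M_\A(a)[\cdots]$ and
$M_\B(a)[\cdots]$ applied componentwise, nullary ones included; and
\item $\alpha_\A\varphi\sqsubseteq\alpha_\B\psi$ for all $(\varphi,\psi)\in K$.
\end{itemize}
The three theorems of this section hold for tree automata, hence for word
automata.

\begin{theorem}[soundness with a remainder]\label{thm:sound}
If $S$ is naturally ordered and $\A\chain\B$, then $(\A,\B)$ has a remainder.
\end{theorem}

\begin{theorem}[two simulations suffice]\label{thm:two}
If $S$ is polyhedral, the following are equivalent: $\A\chain\B$; the pair
$(\A,\B)$ has an invariant; $\A\bfs\B$. For word automata they are also
equivalent to $\A\fbs\B$.
\end{theorem}

\begin{theorem}[completeness]\label{thm:complete}
If $S$ is $\N$, $\Qp$ or $\Rp$ and $(\A,\B)$ has a remainder, then $\A\bfs\B$.
\end{theorem}

Together they give Theorem~\ref{thm:main}.1.

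\begin{proof}[Proof of Theorem~\ref{thm:sound}]
Remainders of consecutive steps add up by disjoint union. So it suffices to
treat a single simulation matrix $X$. Below, $t=a(t_1,\dots,t_n)$, and $I$
ranges over the nonempty subsets of $\{1,\dots,n\}$.

If $X$ is forward, choose $\delta$ and $\Delta(a)$ with
\[
 \alpha_\B X=\alpha_\A+\delta,\qquad
 M_\B(a)X^{\otimes n}=XM_\A(a)+\Delta(a).
\]
Define $\rho(t)\in S^{Q_\B}$ recursively by
\[
 \rho(t)=\Delta(a)[\Phi_\A(t_1),\dots,\Phi_\A(t_n)]
         +\sum_I M_\B(a)[\xi^I_1,\dots,\xi^I_n],
\]
where $\xi^I_i=\rho(t_i)$ for $i\in I$ and $\xi^I_i=X\Phi_\A(t_i)$ otherwise.
Induction and multilinear expansion give $\Phi_\B(t)=X\Phi_\A(t)+\rho(t)$.
Hence
\[
 L(\B)(t)=L(\A)(t)+\delta\,\Phi_\A(t)+\alpha_\B\,\rho(t).
\]
The pair $(\Phi_\A(t),\rho(t))$ is a multilinear function of the pairs
$(\Phi_\A(t_i),\rho(t_i))$. It is therefore the map $\Phi$ of an automaton
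with states $Q_\A+Q_\B$. With initial vector $(\delta,\alpha_\B)$, this
automaton is a remainder.

If $X$ is backward, write $\alpha_\B=\alpha_\A X+\delta$ and
$XM_\B(a)=M_\A(a)X^{\otimes n}+\Delta(a)$. Put
\[
 \rho(t)=\Delta(a)[\Phi_\B(t_1),\dots,\Phi_\B(t_n)]
         +\sum_I M_\A(a)[\xi^I_1,\dots,\xi^I_n],
\]
where now $\xi^I_i=\rho(t_i)$ for $i\in I$ and $\xi^I_i=\Phi_\A(t_i)$
otherwise. By induction, $X\Phi_\B(t)=\Phi_\A(t)+\rho(t)$. The automaton that
computes $(\Phi_\A,\Phi_\B,\rho)$, with initial vector $(0,\delta,\alpha_\A)$,
is a remainder.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
Let $\A=\A_0,\dots,\A_k=\B$ be a chain with matrices $X_1,\dots,X_k$. Let $K'$
consist of the tuples of column vectors $(\varphi_0,\dots,\varphi_k)$ such
that
\[
 X_i\varphi_{i-1}\sqsubseteq\varphi_i\ \text{ at forward steps},\qquad
 \varphi_{i-1}\sqsubseteq X_i\varphi_i\ \text{ at backward steps}.
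\]
As $S$ is polyhedral, $K'$ is finitely generated. It is closed under the
operations. Indeed, given $n$ tuples $\varphi^1,\dots,\varphi^n\in K'$, at a
forward step we have
\[
 X_iM_{i-1}(a)[\varphi^1_{i-1},\dots]
 \sqsubseteq M_i(a)[X_i\varphi^1_{i-1},\dots]
 \sqsubseteq M_i(a)[\varphi^1_i,\dots],
\]
and at a backward step we have
\[
 M_{i-1}(a)[\varphi^1_{i-1},\dots]
 \sqsubseteq M_{i-1}(a)[X_i\varphi^1_i,\dots]
 \sqsubseteq X_iM_i(a)[\varphi^1_i,\dots].
\]
In both cases the condition on initial vectors gives
$\alpha_{i-1}\varphi_{i-1}\sqsubseteq\alpha_i\varphi_i$ on $K'$. So the
projection of $K'$ to $(\varphi_0,\varphi_k)$ is an invariant.

Next let $K$ be an invariant, generated by the columns of a block matrix
$\binom{G}{H}$. Apply each operation to each tuple of generators, and express
the result in terms of the generators. This gives matrices $M_\C(a)$ with
\[
 M_\A(a)G^{\otimes n}=GM_\C(a),\qquad M_\B(a)H^{\otimes n}=HM_\C(a).
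\]
Put $\alpha_\C=\alpha_\B H$, so that $\alpha_\A G\sqsubseteq\alpha_\C$. Then
$G$ witnesses $\A\bwd\C$ and $H$ witnesses $\C\fwd\B$.

Clearly $\bfs$ and $\fbs$ imply $\chain$. For word automata, applying what we
have proved to the transposes shows that $\chain$ implies $\fbs$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:complete}]
Let $\D$ be a remainder. Let $V$ be the linear span of the vectors
$(\Phi_\A(t),\Phi_\D(t),\Phi_\B(t))$, taken over $\mathbb R$ if $S=\Rp$ and
over $\mathbb Q$ otherwise. By multilinearity, $V$ is closed under the
operations. Every $(\varphi,\chi,\psi)\in V$ satisfies
$\alpha_\A\varphi+\alpha_\D\chi=\alpha_\B\psi$.

Let $K'$ be the set of vectors in $V$ with entries in $S$. It too is closed
under the operations. After clearing denominators and moving negative terms
across, $V$ is defined by equations $Ux=U'x$ with $U,U'$ over $S$. Hence $K'$
is finitely generated. Since $\alpha_\D\chi\ge0$ on $K'$, the projection of
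$K'$ to $(\varphi,\psi)$ is an invariant. Apply Theorem~\ref{thm:two}.
\end{proof}

\begin{remark}[the weight $\infty$]
Suppose that $\A$ and $\B$ have weights in $\Rp$ and are connected by a chain
over $[0,\infty]$, the plus-times semiring of~\cite{UH}.
Theorem~\ref{thm:sound} gives a remainder whose language has finite values.
Any of its runs that uses the weight $\infty$ also uses the weight $0$, so
$\infty$ can be replaced by $0$. Thus $\A\chain\B$ holds over $\Rp$ already.
\end{remark}

\section{Undecidability for Plus-Times Automata}\label{sec:undec}

From now on all automata are word automata.

\subsection{Statement of the Result}

We first describe backward partial execution (BPE) with the whole state space
as its parameter~\cite[Definition~4.2]{UH}. Applied $\ell\ge1$ times to an
automaton $\B=(Q,M,\alpha',\beta)$ with positive entries, it gives the
following automaton $\B_\ell$, which runs $\B$ with a delay of $\ell$ letters.
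\begin{itemize}
\item The states are the words $u$ with $|u|<\ell$, and the pairs $(q,u)$ with
$q\in Q$ and $|u|=\ell$. The empty word is initial with weight $1$.
\item On a letter $a$, there is a transition $u\to ua$ of weight $1$ if
$|ua|<\ell$; a transition $u\to(q,ua)$ of weight $\alpha'_q$ if $|ua|=\ell$;
and a transition $(q,bu)\to(q',ua)$ of weight $M(b)_{q,q'}$.
\item The final weight is $L(\B)(u)$ at $u$, and $(M(u)\beta)_q$ at $(q,u)$.
\end{itemize}
Clearly $L(\B_\ell)=L(\B)$.

\begin{theorem}[hard instances]\label{thm:hard}
There are a machine $\mathcal M$ with a $\Sigma^0_1$-complete halting problem,
an alphabet $\Sigma$, and matrices $M(a)\in\N^{6\times6}$ $(a\in\Sigma)$ and
$\beta\in\N^6$ with positive entries, such that the following holds. From an
input of $\mathcal M$ one can compute positive $\alpha,\alpha'\in\N^6$ for
which $\A=(Q,M,\alpha,\beta)$ and $\B=(Q,M,\alpha',\beta)$ satisfy:
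\begin{enumerate}
\item the series $f=L(\B)-L(\A)$ is nonnegative;
\item if $\mathcal M$ halts, then $\A\fwd\B_\ell$ for some $\ell$, and $f$ is
$\N$-rational;
\item if $\mathcal M$ does not halt, then $f$ is not $\Rp$-rational.
\end{enumerate}
\end{theorem}

In the proof, a word is a guess of the computation of $\mathcal M$. A linear
quantity $x$ stays bounded while the guess is right. At the first mistake the
state vector falls into one of two opposite cones, where it remains and grows.
Squaring identifies the two cones, and $f$ will be $x^2$ up to scaling.

\subsection{A Rewriting System with Aperiodic Runs}

A \emph{clockwise Turing machine} has a finite state set $R$, a tape alphabet
$\Gamma$, and a partial function
$T\colon R\times\Gamma\to(\Gamma\cup\Gamma^2)\times R$. Its tape is a nonempty
queue. The configuration $(r,\gamma v)$ steps to $(r',vu)$ if
$T(r,\gamma)=(u,r')$, and the machine halts if $T(r,\gamma)$ is undefined.
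These machines simulate deterministic Turing machines~\cite{NW}. Fix one whose
halting problem is $\Sigma^0_1$-complete.

Add a tape symbol $\diamond$ with $T(r,\diamond)=(\diamond\diamond,r)$ for all
$r$, and append one $\diamond$ to the input. This does not affect halting. In
an infinite run, $\diamond$ is read infinitely often, so the length of the
tape tends to infinity. Let $\mathcal M$ be the resulting machine.

Let $\Sigma$ be the following set of \emph{rules} $a=(p_a,u_a)$, which are
pairs of words over $R+\Gamma$:
\[
 \text{copy rules }(\gamma,\gamma)\ \text{ for }\gamma\in\Gamma,\qquad
 \text{control rules }(r\gamma,ur')\ \text{ for }T(r,\gamma)=(u,r').
\]
A rule $a$ rewrites $p_aq$ to $qu_a$. At most one rule applies to any word, and
\begin{equation}\label{eq:len}
 1\le|p_a|\le2,\qquad |p_a|\le|u_a|.
\end{equation}
A control rule takes $r\gamma v$ to $vur'$, and $|vu|$ copy rules then lead to
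$r'vu$. So rewriting from the initial configuration $q_\varepsilon$, a word of
length at least two, simulates $\mathcal M$.

Let $\omega$ be the sequence of rules applied. It is finite exactly when
$\mathcal M$ halts. Otherwise it contains infinitely many control rules with
unbounded gaps between them, so \emph{it is not ultimately periodic}. Call
$w\in\Sigma^*$ \emph{legal} if it is a prefix of $\omega$, and then write
$q_w$ for the word reached. By~\eqref{eq:len}, $|q_w|\ge2$.

\subsection{Encoding by Positive Matrices}

Identify the $k$ symbols of $R+\Gamma$ with the digits $4,8,\dots,4k$. Let
$\theta=32k+1$, and put
\[
 [d_1\cdots d_n]=\sum_{i=1}^n d_i\theta^{-i}\ \in\ [0,\tfrac18].
\]
For a rule $a=(p,u)$, let $N(a)$ be the matrix of the linear map
\begin{equation}\label{eq:N}
 (x,s,e)\ \longmapsto\
 \bigl(\theta^{|p|}(x+[u]s-[p]e),\ \theta^{|p|-|u|}s,\ e\bigr)
\end{equation}
on row vectors. For every $w\in\Sigma^*$ define
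\[
 z_w=(x_w,s_w,1)=([q_\varepsilon],\theta^{-|q_\varepsilon|},1)\,N(w).
\]
We change coordinates by $z=yG$, where
\[
 G=\begin{pmatrix}1&2&-1\\1&-1&2\\1&-1&-1\end{pmatrix},
 \qquad y=\tfrac13\,(x+s,\ x+e,\ x-s-e).
\]
Then $x=y_1+y_2+y_3$, and
\begin{equation}\label{eq:cone}
 |x|>|s|+|e|\ \Longrightarrow\
 \text{all entries of $y$ have the strict sign of $x$}.
\end{equation}
Put $y_w=z_wG^{-1}$ and $P(a)=GN(a)G^{-1}$, so that $y_{wa}=y_wP(a)$.

\begin{lemma}[legal and illegal words]\label{lem:escape}
\leavevmode
\begin{enumerate}
\item Each $P(a)$ has positive entries, and its row sums are at least $2$.
\item If $w$ is legal, then $z_w=([q_w],\theta^{-|q_w|},1)$. In particular
$0\le x_w\le\frac18$.
\item If $w$ is illegal, then the entries of $y_w$ are all positive or all
negative, and $|x_{wv}|\ge2^{|v|}$ for every $v\in\Sigma^*$.
\end{enumerate}
\end{lemma}

\begin{proof}
1. Each row $(x,s,e)$ of $G$ has $x=1$ and $|s|+|e|\le3$. By~\eqref{eq:len},
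its image $(x',s',e')$ under~\eqref{eq:N} satisfies
\[
 x'\ge\theta(1-\tfrac38)>3\ge|s'|+|e'|.
\]
By~\eqref{eq:cone} the corresponding row of $P(a)$ is positive. Its sum is $x'$.

2. We use induction on $w$. If the formula holds for $w$ and $a=(p,u)$ is any
rule, then
\begin{equation}\label{eq:step}
 x_{wa}=\theta^{|p|}([q_wu]-[p]),\qquad
 s_{wa}=\theta^{|p|-|u|-|q_w|}\le1.
\end{equation}
If $wa$ is legal, then $q_w=pq$ and $q_{wa}=qu$ for some $q$. The two values
in~\eqref{eq:step} are then $[qu]$ and $\theta^{-|qu|}$.

3. Suppose first that $w$ is legal and $wa$ is not, where $a=(p,u)$. Then $p$
is not a prefix of $q_w$. As $|q_w|\ge2\ge|p|$, the words $q_wu$ and $p$ first
differ at some position $j\le|p|$. Their digits there differ by at least $4$.
The later digits of each contribute between $0$ and $\theta^{-j}/8$. By
\eqref{eq:step},
\[
 |x_{wa}|\ge\theta^{|p|-j}(4-\tfrac18)>2\ge s_{wa}+1.
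\]
So $y_{wa}$ has constant sign by~\eqref{eq:cone}. By item~1, each further
letter preserves that sign and at least doubles $|x|$. Every illegal word
extends such a word $wa$.
\end{proof}

The next lemma is the obstruction to rationality.

\begin{lemma}[a unique bounded branch is periodic]\label{lem:branch}
Let $g$ be an $\Rp$-rational series. Suppose that $a_1a_2\cdots$ is the only
infinite word on whose prefixes $g$ is bounded. Then this word is ultimately
periodic.
\end{lemma}

\begin{proof}
Let $g=L(\D)$ with $\D$ weighted in $\Rp$, and put
$v_n=\alpha_\D M_\D(a_1\cdots a_n)$. There are $n<m$ such that $v_n$ and $v_m$
have the same support. Thus $v_m\le\kappa v_n$ for some constant $\kappa$.
Since all weights are nonnegative,
\[
 g(a_1\cdots a_m\,a_{n+1}\cdots a_{n+j})\le\kappa\,g(a_1\cdots a_{n+j})
 \qquad(j\ge0).
\]
So $g$ is bounded on the prefixes of $a_1\cdots a_ma_{n+1}a_{n+2}\cdots$. By
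uniqueness, $a_{m+j}=a_{n+j}$ for all $j\ge1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
For $y\in\mathbb R^3$ let $\sigma(y)=(y_iy_j)_{i\le j}\in\mathbb R^6$. Each
entry of $\sigma(yP(a))$ is a product of two linear forms with positive
coefficients. Hence $\sigma(yP(a))=\sigma(y)\widehat P(a)$ for a positive
rational $6\times6$ matrix $\widehat P(a)$. Also
$(y_1+y_2+y_3)^2=\sigma(y)\beta$ for a vector $\beta$ with entries $1$ and $2$.

Choose a positive integer $c$ such that all $M(a)=c\widehat P(a)$ are integral.
These data do not depend on the input. Given the input, compute a positive
integer $c_0$ and positive $\alpha,\alpha'\in\N^6$ with
$c_0\,\sigma(y_\varepsilon)=\alpha'-\alpha$. Then
\begin{equation}\label{eq:f}
 (\alpha'-\alpha)M(w)=c_0c^{|w|}\sigma(y_w),\qquad f(w)=c_0c^{|w|}x_w^2 .
\end{equation}
This proves item~1.

Suppose that $\mathcal M$ halts, and let $\ell=|\omega|+1$. Every word $w$ of
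length $\ell$ is illegal, so $\sigma(y_w)$ is positive by
Lemma~\ref{lem:escape}.3. By~\eqref{eq:f},
\begin{equation}\label{eq:dom}
 \alpha M(w)\le\alpha'M(w)\qquad(|w|=\ell).
\end{equation}
Define a matrix $X$ with rows indexed by the states of $\B_\ell$. Its row $u$
is $\alpha M(u)$, and its row $(q,u)$ is the $q$-th row of $M(u)$. We check
that $X$ witnesses $\A\fwd\B_\ell$.
\begin{itemize}
\item The condition on initial vectors is the equality $\alpha=\alpha$.
\item The condition $XM(a)\le M_{\B_\ell}(a)X$ is~\eqref{eq:dom} in the rows
$u$ with $|u|=\ell-1$. In all other rows it is an equality.
\item The condition on final vectors is $L(\A)(u)\le L(\B)(u)$ in row $u$, and
an equality in row $(q,u)$.
\end{itemize}
Since $L(\B_\ell)=L(\B)$, Theorem~\ref{thm:sound} over $\N$ shows that $f$ is
$\N$-rational. This proves item~2.

Suppose that $\mathcal M$ does not halt. By Lemma~\ref{lem:escape}, $\omega$
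is the only infinite word on whose prefixes $x_w^2$ is bounded. It is not
ultimately periodic. So $w\mapsto x_w^2$ is not $\Rp$-rational, by
Lemma~\ref{lem:branch}. Dividing the weights of an automaton for $f$ by $c$
and $c_0$ would give an automaton for this series. Hence $f$ is not
$\Rp$-rational either.
\end{proof}

\subsection{Consequences}

The first corollary contains Theorem~\ref{thm:main}.2. Over $\Rp$ the input
weights are understood to be rational.

\begin{corollary}[existence of a chain]\label{cor:chain}
Over each of $\N,\Qp,\Rp$, the relation $\chain$ is $\Sigma^0_1$-complete, and
it is hard already on the instances of Theorem~\ref{thm:hard}. No computable
function of $(\A,\B)$ bounds the least number of states of an automaton $\C$
with $\A\bwd\C\fwd\B$, when one exists. It is undecidable whether repeated
partial execution creates a forward simulation matrix.
\end{corollary}

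\begin{proof}
Hardness follows from Theorems~\ref{thm:main}.1 and~\ref{thm:hard}. Over $\N$
and $\Qp$, chains can be enumerated. Over $\Rp$, the existence of $\C$ and of
the two matrices, for a given number of states, is a sentence in the decidable
theory of the reals. This gives semidecidability.

A computable bound for any of the three semirings would let us decide halting
by the same test over the reals. Finally, if $\mathcal M$ halts then BPE
succeeds. Otherwise no chain exists, so no partial execution succeeds.
\end{proof}

\begin{corollary}[$\N$-rationality]\label{cor:Nrat}
It is undecidable whether a $\mathbb Z$-rational series is $\N$-rational,
whether it is $\Qp$-rational, and whether it is $\Rp$-rational. This holds for
series that are guaranteed to be nonnegative and are given by six-state
automata in which only the initial vector varies.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:hard} to the $\mathbb Z$-weighted automaton
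$(Q,M,\alpha'-\alpha,\beta)$.
\end{proof}

\begin{remark}[probabilities and alphabets]
Multiplying all weights by a small positive rational makes $\A$ and $\B$
substochastic, and does not affect rationality over $\Qp$ or $\Rp$. So the
result applies to the probabilistic systems of~\cite{UH}.

Two letters suffice, at the cost of more states. Encode $\Sigma$ by binary
words of equal length and give weight $0$ to all words that are not encodings.
Rationality is preserved in one direction by subdividing transitions, and in
the other by multiplying the matrices along each code word. For one letter,
$\N$-rationality is decidable by Soittola's theorem~\cite{Soi}, and hence so
is $\chain$ over $\N$.
\end{remark}

A \emph{linear representation} of a stationary process writes the probability
of observing the word $v$ as $\pi E(v)\tau$. A \emph{hidden Markov model} is a
nonnegative representation in which $\sum_aE(a)$ is stochastic, $\pi$ is a
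stationary distribution of it, and $\tau$ is the all-ones vector.

\begin{corollary}[hidden Markov realization]
Given a six-dimensional rational linear representation that is guaranteed to
define a stationary process, it is undecidable whether this process has a
finite hidden Markov model.
\end{corollary}

\begin{proof}
Fix a rational $\lambda>0$ such that $\lambda\sum_aM(a)$ has spectral radius
below $1$. Since $f(\varepsilon)>0$, we can normalize $\lambda^{|w|}f(w)$ by a
rational factor to a probability distribution $\mu$ on $\Sigma^*$. Put
$Z=\sum_w(|w|+1)\mu(w)$.

Take any representation $\mu(w)=\iota E(w)\nu$ in which $W=\sum_aE(a)$ has
spectral radius below $1$. Add a letter $\#$, and set
\[
 E(\#)=\nu\iota,\qquad \tau=(I-W)^{-1}\nu,\qquad
 \pi=Z^{-1}\iota(I-W)^{-1}.
\]
Then $\iota\tau=\pi\tau=1$ and $\pi\nu=Z^{-1}$. It follows that
$(W+\nu\iota)\tau=\tau$ and $\pi(W+\nu\iota)=\pi$. Expanding
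$(I-W)^{-1}=\sum_wE(w)$ writes $p(v)=\pi E(v)\tau$ as $Z^{-1}$ times a sum of
products of values of $\mu$. Thus $p$ is the law of a stationary process, and
it does not depend on the representation chosen. The automaton for $f$ gives a
six-dimensional rational representation of $p$.

We have $p(\#w\#)=\mu(w)/Z$ for $w\in\Sigma^*$. So a hidden Markov model for
$p$ makes $f$ an $\Rp$-rational series. Conversely, if $f$ is $\Rp$-rational,
take a nonnegative representation of $\mu$ in which every state lies on a
successful path. Since $\sum_w\mu(w)$ converges, so does $\sum_nW^n$, and
$\tau$ is positive. Conjugating by $\operatorname{diag}(\tau)$ gives a hidden
Markov model for $p$. Now use Theorem~\ref{thm:hard}.
\end{proof}

\begin{corollary}[polyhedral invariants]\label{cor:poly}
There are finitely many fixed rational affine maps of $\mathbb R^5$ for which
the following is undecidable. Given a rational point, is there a closed convex
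polyhedron that contains the point, is sent into itself by each map, and avoids
$\{\xi\mid\xi_1\le-1\}$?
\end{corollary}

\begin{proof}
The maps~\eqref{eq:N} act linearly on $\xi=(x^2,xs,s^2,xe,se,e^2)$ and fix the
last coordinate. They therefore act affinely on the hyperplane $\xi_6=1$. The
given point is the one coming from $z_\varepsilon$. The coordinates $\xi$ and
$\sigma(y)$ differ by an invertible linear map, under which $\xi_1$
corresponds to the form $\beta$.

If $\mathcal M$ halts, take the cone generated by the unit vectors and the
finitely many $\sigma(y_w)$ with $w$ legal. It is preserved by each
$\widehat P(a)$, by Lemma~\ref{lem:escape}, and $\beta$ is nonnegative on it.
Its section by $\xi_6=1$ is a polyhedron as required.

Conversely, let $\Pi$ be such a polyhedron. The closed cone over
$\Pi\times\{1\}$ is finitely generated and preserved by the linear maps, and
$\xi_1+\xi_6\ge0$ on it. Its generators are the states of an $\Rp$-weighted
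automaton for $w\mapsto x_w^2+1$. By Lemmas~\ref{lem:escape}
and~\ref{lem:branch}, $\mathcal M$ halts.
\end{proof}

\section{Inclusion with a Margin}\label{sec:margin}

In the hard instances, the two languages come very close to each other along
$\omega$. We now ask whether a margin between them guarantees a chain. In this
section $S$ is $\Qp$ or $\Rp$.

\begin{definition}[balanced automaton]\label{def:bal}
An automaton $\B$ is \emph{balanced} if there is $\kappa$ such that, for every
$w$, the ratio of any two nonzero entries of $\alpha_\B M_\B(w)$ is at most
$\kappa$.
\end{definition}

Deterministic automata are balanced. So are automata with positive transition
matrices, including those of Theorem~\ref{thm:hard}. The next two theorems
therefore complete the proof of Theorem~\ref{thm:main}.3.

\begin{theorem}[completeness with a margin]\label{thm:margin}
Let $\B$ be balanced and $L(\A)\le L(\B)$. Suppose that for each $\epsilon>0$
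we have $L(\A)(w)\le\epsilon L(\B)(w)$ for all but finitely many $w$. Then
$\A\bfs\B$.
\end{theorem}

\begin{theorem}[a margin alone is not enough]\label{thm:gap}
The relation $\A'\chain\B'$ is undecidable under the guarantee that
$L(\A')(u)\le2^{-|u|}L(\B')(u)$ for all $u$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:margin}]
By Theorem~\ref{thm:complete} it suffices to show that $f=L(\B)-L(\A)$ is
$S$-rational. Write $L_p$ for the language computed from a single state $p$ of
either automaton. Delete the states of $\A$ with $L_p=0$. Put
$u(w)=\alpha_\A M_\A(w)$ and $v(w)=\alpha_\B M_\B(w)$. Let $m(w)$ be the least
nonzero entry of $v(w)$, or $0$ if there is none.

For each $p\in Q_\A$ fix a word $z_p$ with $L_p(z_p)>0$. Then
\[
 u(w)_pL_p(z_p)\le L(\A)(wz_p),\qquad
 L(\B)(wz_p)\le\kappa\,m(w)\sum_{q\in Q_\B}L_q(z_p).
\]
So the hypothesis gives, for each $\epsilon>0$,
\begin{equation}\label{eq:small}
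 u(w)_p\le\epsilon\,m(w)\quad\text{for all $p$ and all sufficiently long $w$}.
\end{equation}

The \emph{type} of $w$ is the pair of supports of $u(w)$ and $v(w)$. Fix one
word of each type that occurs, and let $\bar w$ be the chosen word of the type
of $w$. Put $t=m(w)/\max_qv(\bar w)_q$, or $t=0$ if $v(w)=0$. Then
$t\,v(\bar w)\le v(w)$. There are finitely many types, so~\eqref{eq:small}
gives $u(w)\le t\,u(\bar w)$ for all sufficiently long $w$. For these words,
all coefficients in the identity
\[
 w^{-1}f=t\,\bar w^{-1}f
  +\sum_{q\in Q_\B}\bigl(v(w)-t\,v(\bar w)\bigr)_qL_q
  +\sum_{p\in Q_\A}\bigl(t\,u(\bar w)-u(w)\bigr)_pL_p
\]
belong to $S$. Choose $n$ larger than every $|\bar w|$ and such that this
applies to all words of length $n$. The series $L_p$, $L_q$ and $w^{-1}f$ with
$|w|<n$ are nonnegative. They generate a semimodule that contains $f$ and is
closed under residuals. Apply Lemma~\ref{lem:stable}.
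\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
Take $\A,\B,f$ from Theorem~\ref{thm:hard}, and put $h(w)=2^{|w|}L(\A)(w)$.
Add letters $0,1,\#$. For $v\in\{0,1\}^*$ let
\[
 \xi(v)=8^{|v|_0}\,2^{-|v|_1},\qquad \eta(v)=2^{-|v|_0}\,8^{|v|_1},
\]
where $|v|_i$ counts the occurrences of $i$. We can construct $\Qp$-weighted
automata with
\[
 L(\A')(v\#w)=L(\A)(w),\qquad
 L(\B')(v\#w)=L(\B)(w)+\bigl(\xi(v)+\eta(v)\bigr)h(w)
\]
for $v\in\{0,1\}^*$ and $w\in\Sigma^*$, and with weight $0$ on all other
words. Since $\xi(v)\eta(v)=4^{|v|}$, we have $\xi(v)+\eta(v)\ge2^{|v|+1}$.
This gives the guarantee.

For real $\lambda,\mu$ define
\[
 F_{\lambda,\mu}(v\#w)=f(w)+\bigl(\lambda\xi(v)+\mu\eta(v)\bigr)h(w),
\]
again with value $0$ elsewhere. Then $L(\B')-L(\A')=F_{1,1}$. If $\mathcal M$
halts, this series is $\Qp$-rational because $f$ is.

Conversely, suppose that $F_{1,1}$ is $\Rp$-rational, and let $\mathcal K$ be
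a semimodule for it as in Lemma~\ref{lem:stable}. The set
$\Pi=\{(\lambda,\mu)\mid F_{\lambda,\mu}\in\mathcal K\}$ is the preimage of a
finitely generated cone under an affine map, so it is a closed polyhedron. It
contains $(1,1)$. Taking residuals by $0$ and by $1$ shows that it is closed
under
\[
 (\lambda,\mu)\mapsto(8\lambda,\mu/2)\qquad\text{and}\qquad
 (\lambda,\mu)\mapsto(\lambda/2,8\mu).
\]
The projection of $\Pi$ to the second coordinate is a polyhedron, hence
closed, and it contains every $2^{-n}$. So $(\lambda,0)\in\Pi$ for some
$\lambda$. Then $(2^{-n}\lambda,0)\in\Pi$ for all $n$, whence $(0,0)\in\Pi$.
Thus $\#^{-1}F_{0,0}\in\mathcal K$. This series restricts to $f$ on
$\Sigma^*$, so $f$ is $\Rp$-rational and $\mathcal M$ halts.
Theorem~\ref{thm:main}.1 finishes the proof.
\end{proof}

\section{Chains for Max-Plus Automata}\label{sec:maxplus}

Over the max-plus semiring, $\B$ itself is a remainder whenever inclusion
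holds, so remainders carry no information. Theorem~\ref{thm:two} still reduces
every chain to two simulations. Existence of a single simulation matrix is
decidable~\cite[Section~6]{UH}, but existence of two consecutive ones is not.
The proof uses the counter-checking technique of~\cite{ABK}.

\begin{theorem}[max-plus chains]
For max-plus automata with integer weights, no decidable relation lies between
$\bfs$ and language inclusion. In particular $\chain$ is undecidable.
\end{theorem}

\begin{proof}
Consider deterministic two-counter machines started with zero
counters~\cite{Min}. The edges of the control graph have types
$\mathsf{inc}_i$, $\mathsf{dec}_i$ and $\mathsf{zero}_i$, for $i=1,2$. An edge
$\mathsf{dec}_i$ is enabled when counter $i$ is positive, and an edge
$\mathsf{zero}_i$ when it is zero. There are two halting states, one accepting
and one rejecting. The accepting machines and the rejecting machines form
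recursively inseparable sets.

Use the edges as letters, and call a word legal if it is a prefix of the
computation. Weights not mentioned below are $-\infty$. Let $\A$ be the
control graph, with weight $0$ on each edge, initial weight $0$ at the start
state, and final weight $0$ at the accepting state. Let $\B$ have states
$1^\pm,2^\pm,\top$, as follows.
\begin{itemize}
\item The state $i^\pm$ has initial weight $0$. On each letter it has a loop
whose weight is $\pm$ the effect of that letter on counter $i$.
\item Letters of type $\mathsf{zero}_i$ lead from $i^+$ to $\top$ with weight
$-1$. Letters of type $\mathsf{dec}_i$ lead from $i^-$ to $\top$ with weight
$0$.
\item The state $\top$ has final weight $0$ and a loop of weight $0$ on each
letter.
\end{itemize}
Write $u(w)=\alpha_\A M_\A(w)$ and $v(w)=\alpha_\B M_\B(w)$. After a legal
word, the entry of $v$ at $i^\pm$ is $\pm$ the value of counter $i$, and
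$v_\top\le-1$. The first illegal letter either leaves the control graph, so
that $u=-\infty$, or is a disabled edge, so that $v_\top\ge0$.

If the machine accepts, its computation $w$ has $L(\A)(w)=0>L(\B)(w)$, and
inclusion fails.

If it rejects, let $K_0=\{(u,v)\mid u_p\le v_\top\text{ for all }p\}$. This
semimodule is finitely generated and closed under the transition matrices,
and $u\beta_\A\le v\beta_\B$ holds on it. It contains $(u(w),v(w))$ for every
illegal $w$. There are finitely many legal words, and $L(\A)=-\infty$ on them.
So their pairs $(u(w),v(w))$, together with $K_0$, generate an invariant for
the transposes of $\A$ and $\B$. By Theorem~\ref{thm:two}, $\A\bfs\B$.

A decidable relation between $\bfs$ and inclusion would therefore separate the
two sets of machines.
\end{proof}

\section{Related Work}\label{sec:related}

Simulation matrices, partial execution and the implication~\eqref{eq:UH} are
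due to Urabe and Hasuo~\cite{UH}, who build on the coalgebraic theory
of~\cite{Has}.

For language \emph{equivalence}, with equations in place of inequalities,
chains are complete over $\N$~\cite{BLS} and over $\Qp$ and $\Rp$~\cite{SW}.
\'Esik and Maletti~\cite{EM1,EM2} studied this property for general semirings
and for tree automata. The construction of an intermediate automaton from
generators comes from these works, and our proof of Theorem~\ref{thm:complete}
follows the method of Sokolova and Woracek~\cite{SW}. For words, that theorem
also follows from their results, applied to $\A+\D$ and $\B$. What
Section~\ref{sec:chains} adds is the necessity of a remainder and the collapse
of chains of inequalities.

Encoding pairs of words by $3\times3$ matrices goes back to
Paterson~\cite{Pat}. Squares of such encodings were used by Claus~\cite{Cla}
and by Blondel and Canterini~\cite{BC} for the emptiness problem of
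probabilistic automata. Rote~\cite{Rote} obtained undecidability of that
problem with fixed positive $6\times6$ matrices. These results concern the
sign of a series, whereas our series are nonnegative by construction.

The closest precursor of Lemma~\ref{lem:escape} is the work of Fijalkow et
al.~\cite{Fij}. They use such matrices, together with a nonconvex invariant
region entered after a mismatch, to prove that existence of \emph{semilinear}
invariants is undecidable. They leave the convex case open. We combine their
idea with a simplicial cone, whose two signs are merged by squaring, and with
Lemma~\ref{lem:branch}, which excludes nonnegative representations of every
size. Monniaux~\cite{Mon} settled the convex case for programs with linear
guards and six variables, leaving dimensions two to five open.
Corollary~\ref{cor:poly} needs five variables, one control location, and no
guard apart from the description of the bad states. On the other hand, his
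programs are deterministic and his invariants can be taken bounded, which is
not so for ours.

Decision procedures for $\N$-rationality are known for one letter~\cite{Soi}
and for commutative series of polynomial growth~\cite{Lopez}.
Corollary~\ref{cor:Nrat} shows that they have no extension to all
$\mathbb Z$-rational series. The realization problem for hidden Markov models
is surveyed in~\cite{Vid}.

\section{Conclusions and Future Work}\label{sec:concl}

Over the plus-times semirings, finite chains of simulation matrices prove
exactly those inclusions whose difference is rational with nonnegative
weights. One intermediate automaton is always enough, but its existence is
undecidable and its size has no computable bound.

Several questions remain. We do not know whether six states are necessary in
Theorem~\ref{thm:hard}. Our reduction depends on exponential growth after a
mistake, so it does not settle $\N$-rationality for noncommutative series of
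polynomial growth~\cite{Lopez}. Finally, the hard instances are squares, and
so have short proofs of nonnegativity that no chain expresses. This suggests
studying simulations defined by semidefinite constraints.

\end{document}
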